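# Absolutely continuous spectrum for Schrödinger operators over nonlinear circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators whose potential is obtained by sampling a function $v$ along an orbit of a circle homeomorphism $T$. The map $T$ can be a critical circle map, a map with breaks, or a diffeomorphism that is not smoothly linearizable, and its rotation number can be any irrational. We prove that, if $v$ is small in $C^2$, then absolutely continuous spectrum fills most of $[-2,2]$. This extends the theorems of Dinaburg–Sinai and Avila–Fayad–Krikorian beyond rotations. The proof shows that renormalization drives the associated ${\rm SL}(2,\mathbb R)$ cocycles to constant rotations at an exponential rate.

## 1. Introduction and main results

Let $T$ be an orientation-preserving homeomorphism of $\mathbb T=\mathbb R/\mathbb Z$ with irrational rotation number $\alpha$. This paper is concerned with the operators
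$$
(H_xu)_t=u_{t+1}+u_{t-1}+v(T^tx)u_t\,,\qquad t\in\mathbb Z\,,
\tag{1.1}
$$
on $\ell^2(\mathbb Z)$, where $x\in\mathbb T$ and $v:\mathbb T\to\mathbb R$, and with the matrix products
$$
A^t(x)=A(T^{t-1}x)\cdots A(Tx)A(x)\,,\qquad A:\mathbb T\to{\rm SL}(2,\mathbb R)\,.
\tag{1.2}
$$
The transfer matrices for the equation $H_xu=Eu$ are products of this type, with $A$ equal to
$$
S_E(x)=\begin{bmatrix}E-v(x)&-1\\ 1&0\end{bmatrix}.
\tag{1.3}
$$

**Definition 1.1.** *The map $T$ is of Denjoy class if it is absolutely continuous and $\log DT$ has bounded variation. It is a critical circle map if it is of class $C^3$ and has exactly one critical point, near which it takes the form $x\mapsto x^p$ in suitable $C^3$ coordinates, with $p\ge3$ odd. In either case we call $T$ admissible.*

The Denjoy class contains all $C^2$ diffeomorphisms. It also contains the piecewise $C^2$ maps with finitely many breaks, meaning jumps of the derivative between positive values.

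An admissible map is conjugate to the rotation by $\alpha$ via a homeomorphism $h$ [1,5,9]. So $H_x$ is a quasiperiodic operator with sampling function $v\circ h^{-1}$. But this function is usually rough, even when $T$ and $v$ are analytic. For a critical circle map, $h$ is always singular [12].

If $T$ is a rotation, then small smooth potentials have absolutely continuous spectrum. For analytic $v$ and Diophantine $\alpha$ this is the theorem of Dinaburg and Sinai [4]. It was strengthened by Eliasson [14] and carried over to finite smoothness in [26]. Avila, Fayad, and Krikorian [22] removed the arithmetic condition for analytic $v$, and Argentieri and Fayad [29] did so for $C^\infty$ potentials.

Roughness works in the opposite direction. There is no absolutely continuous spectrum if the sampling function has a jump [17], or if it is a generic continuous function [18]. There is none for many interval exchange transformations either, even with smooth potentials [20].

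The study of (1.1) for nonlinear $T$ was initiated by Jitomirskaya and Kocić [27]. If $T$ is analytically linearizable, then the theory for rotations applies. For general diffeomorphisms, critical circle maps, and maps with breaks, the known results concern the absence of eigenvalues and singular continuous spectrum [25,27,28]. As far as we know, it has remained open whether small smooth potentials over these maps have any absolutely continuous spectrum. We show that they do.

Denote by $\mathcal F$ the space of Lipschitz functions on $\mathbb T$ whose derivative has bounded variation, with the norm $\|f\|_{\mathcal F}=\sup|f|+\operatorname{Var}Df$. It contains $C^2(\mathbb T)$. The same notation is used for matrix functions. Let $a_1,a_2,\ldots$ be the partial quotients of $\alpha$. Some additional conclusions hold under the condition
$$
\lim_{n\to\infty}\tfrac1n\log a_n=0\,,
\tag{1.4}
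$$
which is satisfied by almost every $\alpha$.

**Theorem 1.2.** *Let $T$ be admissible, and let $\varepsilon>0$. There exists $r>0$ such that, if $\|v\|_{\mathcal F}<r$, then there is a compact set $\mathcal E\subset(-2,2)$ of Lebesgue measure larger than $4-\varepsilon$ with the following properties, for every $x\in\mathbb T$.*

*(a) The restriction to $\mathcal E$ of the spectral measure of $H_x$ is equivalent to Lebesgue measure on $\mathcal E$.*

*(b) If $E\in\mathcal E$, then all solutions of $H_xu=Eu$ are bounded.*

*(c) If $E\in\mathcal E$ and (1.4) holds, then the solutions are spanned by a Bloch wave $u_t=e^{2\pi it\rho}\psi(T^tx)$ and its complex conjugate, with $\rho$ real and $\psi$ continuous.*

Written in terms of the rotation, this gives absolutely continuous spectrum for some singular sampling functions.

**Corollary 1.3.** *For every irrational $\alpha$ there exists a nonconstant continuous function $f$ on $\mathbb T$, of bounded variation and with $Df=0$ almost everywhere, such that the operator with potential $t\mapsto\lambda f(y+t\alpha)$ has some absolutely continuous spectrum, for all $y$ and all sufficiently small $\lambda$.*

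To see this, choose $T$ with rotation number $\alpha$ from the critical family $x\mapsto x+\Omega-\frac1{2\pi}\sin(2\pi x)$, and set $f=\cos(2\pi h^{-1})$. Since $h$ is singular [12], so is $h^{-1}$.

Theorem 1.2 follows from a result on general products (1.2). Denote by $R_\theta$ the rotation of $\mathbb R^2$ by the angle $2\pi\theta$. Assume that $A$ is continuous and homotopic to a constant. Then the action of $A(x)$ on the circle $\mathbb R/\mathbb Z$ of rays in $\mathbb R^2$ has a lift to $\mathbb R$ that is continuous in $x$. The mean displacement per step under the lift of $A^t(x)$ converges uniformly to a constant, as $t\to\infty$ [6]. This constant, taken modulo $1$, is the fibered rotation number $\operatorname{rot}(A)$.

**Theorem 1.4.** *Let $T$ be admissible, and let $\varepsilon>0$. There exist $r>0$ and a closed set $\mathcal D\subset\mathbb T$ of measure larger than $1-\varepsilon$ with the following property. Assume that $\|A-R_\theta\|_{\mathcal F}<r$ for some $\theta$, and that $\rho=\operatorname{rot}(A)$ belongs to $\mathcal D$. Then there is a continuous function $B:\mathbb T\to{\rm SL}(2,\mathbb R)$ such that*
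$$
B(Tx)^{-1}A(x)B(x)\in{\rm SO}(2)\,,\qquad\|B(x)-\mathbf 1\|<\varepsilon\,,
\tag{1.5}
$$
*for all $x$. If (1.4) holds, then there is also a continuous function $W:\mathbb T\to{\rm SL}(2,\mathbb R)$ such that $W(Tx)^{-1}A(x)W(x)=R_\rho$.*

Fourier methods are of little use here, since $A$ is smooth in one coordinate and $T$ is a rotation in another. We work in the coordinate where $A$ is smooth, and we follow the logarithmic derivative of the first-return products on a nested sequence of arcs. After normalization, the derivative at a deep level is a convex combination of rotated values of the derivative at an earlier level. The weights are determined by $T$ alone.

Distortion bounds make these combinations mixing. The component that commutes with rotations becomes nearly constant, and a commutation relation forces the constant to be negligible. The other component decays by cancellation, at levels where $\rho$ is far from resonance. The resulting decay is exponential in the level, while the small divisors cost only a power of the level.

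Several ingredients come from earlier work. The renormalization of cocycles through commuting pairs goes back to [13,19]. Diagonalizing one member of a pair, and controlling the other by commutation, is a device from [21,22]; see also [29]. The conditions on $2q_n\rho$ in Section 4 and the passage from rotation numbers to energies are modeled on [22]. Our estimate on products of elliptic matrices with small total variation is in the spirit of [2], and the estimate on variations is an inequality of Lasota–Yorke type [3].

Mixing properties of dynamical partitions were used by Sinai and Khanin [11]. For cocycles with values in ${\rm SO}(2)$, the decay that we prove is related to the improved Denjoy–Koksma inequalities in [23,24,30]. The main new step is Lemma 4.1, which covers the non-commuting component and is uniform in the partial quotients.

Section 2 sets up the renormalization and estimates the weights. A single renormalization step is analyzed in Section 3. Exponential convergence is proved in Section 4, and Theorems 1.2 and 1.4 are deduced in Section 5.

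**Remarks.**

- We make no claim about the spectrum outside $\mathcal E$. In particular, we do not know whether the spectrum is purely absolutely continuous.

- Maps with several critical points are not covered. Our proof of Lemma 2.1 uses that the orbit of an arc at the critical value meets no critical point until just before it returns.

- An arithmetic condition is needed for the last statement in Theorem 1.4. For Liouville rotations, that statement fails already for cocycles with values in ${\rm SO}(2)$.

## 2. Renormalization

Let $p_n/q_n$ be the continued fraction approximants of $\alpha$, and let $\alpha_n=|q_n\alpha-p_n|$. Then
$$
q_{n+1}=a_{n+1}q_n+q_{n-1}\,,\qquad
\alpha_n\ge\alpha_{n+1}+\alpha_{n+2}\,,\qquad
\alpha_nq_{n+1}+\alpha_{n+1}q_n=1\,.
\tag{2.1}
$$
Denote by $\mu$ the unique invariant probability measure of $T$.

Fix a base point $x_0$. If $T$ has a critical point $\xi$, we take $x_0=T\xi$. Otherwise $x_0$ is arbitrary. Let $I_n$ be the closed arc of $\mu$-measure $\alpha_n$ with endpoints $x_0$ and $T^{q_n}x_0$. The arcs $I_n$ and $I_{n+1}$ lie on opposite sides of $x_0$, and $I_{n+2}\subset I_n$. The first return map to
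$$
J_n=I_n\cup I_{n+1}
$$
is $T^{q_{n+1}}$ on $I_n$ and $T^{q_n}$ on $I_{n+1}$. The arcs $T^jI_n$ with $0\le j<q_{n+1}$, together with the arcs $T^jI_{n+1}$ with $0\le j<q_n$, are the atoms of the dynamical partition $\mathcal P_n$. Each of these partitions refines the previous one.

**Convention 1.** We fix $n_0\ge5$ and consider only levels $n\ge n_0-1$. The letters $C$ and $c$ stand for positive constants that depend only on $T$. The same holds for the constants implied by $\asymp$ and $O(\cdot)$. Functions of bounded variation are taken to be right-continuous. Their values and their variation on an arc refer to the interior of that arc.

On $I_n$ we define
$$
A_n=A^{q_{n+1}}\,,\qquad
\nu_n=\sum_{0\le j<q_{n+1}}DT^j\,,\qquad
g_n=\nu_n^{-1}A_n^{-1}DA_n\,.
\tag{2.2}
$$
The values of $g_n$ are real matrices with trace zero. Let $\hat A_n$ be the function on $J_n$ that agrees with $A_n$ on $I_n$ and with $A_{n-1}$ on $I_{n+1}$. This is the first-return product. Define $\hat\nu_n$ and $\hat g_n$ in the same way. Since $\mathcal P_n$ is a partition, we have $\int_{J_n}\hat\nu_n\,dx=1$. By $\operatorname{Var}\hat g_n$ we mean the sum of the variations on $I_n$ and $I_{n+1}$.

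For $N\ge n$, let $\mathcal T(n,N)$ be the set of times $0\le t<q_{N+1}$ for which $T^tI_N\subset J_n$. These times cut $[0,q_{N+1})$ into passes. A long pass starts with a visit to $I_n$ and has length $q_{n+1}$. A short pass starts with a visit to $I_{n+1}$ and has length $q_n$. Since $T^{q_n}I_{n+1}\subset I_n$, two short passes are never consecutive.

The matrix $A_N$ is a product of one factor $\hat A_n\circ T^t$ for each pass. Differentiating this product, we find that on $I_N$,
$$
g_N=\sum_{t\in\mathcal T(n,N)}P_t\,(A^t)^{-1}(\hat g_n\circ T^t)A^t\,,
\qquad
P_t=\frac{(\hat\nu_n\circ T^t)\,DT^t}{\nu_N}\,.
\tag{2.3}
$$
The numerator of $P_t$ is the sum of $DT^j$ over the pass that starts at $t$. Thus $\sum_tP_t=1$.

We use the following known facts.

- If $T$ is of Denjoy class, then $DT^{q_n}\asymp1$ on $\mathbb T$. This is Denjoy's inequality [5].

- If $T$ is a critical circle map, then adjacent atoms of the partition $T^{-1}\mathcal P_n$ have comparable lengths. Furthermore, $DT^j(x)\asymp DT^j(y)$ for $x,y\in I_n$ and $0\le j<q_{n+1}$. These are the real bounds of Herman and Świątek, as stated in [16, Theorem 3.1 (a),(e)].

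In the critical case, $DT$ is comparable to a power of the distance from $\xi$. So $T$ maps adjacent comparable arcs to comparable arcs, and adjacent atoms of $\mathcal P_n$ are comparable as well. The next lemma collects some standard consequences.

**Lemma 2.1.** *There exists $\kappa\in(0,1)$, depending only on $T$, such that:*

*(a) The variation of $\log DT^j$ on $I_n$ is at most $C$, for $0\le j<q_{n+1}$.*

*(b) If $N\ge n$ and an atom $\Delta\in\mathcal P_N$ is contained in $\Delta'\in\mathcal P_n$, then $|\Delta|\le C\kappa^{N-n}|\Delta'|$.*

*(c) $\nu_n\asymp|I_n|^{-1}$ on $I_n$.*

**Proof.** Assume first that $T$ is of Denjoy class. Then (a) holds because the arcs $T^iI_n$ with $i<j$ have disjoint interiors.

For (b), let $N=n+4$. By (2.1) we have $\mu(\Delta')-\mu(\Delta)\ge\alpha_{n+1}-\alpha_{n+4}\ge2\alpha_{n+3}$. So one of the two arcs $T^{\pm q_{n+3}}\Delta$ lies in $\Delta'$. It is disjoint from $\Delta$ and has comparable length. Thus $|\Delta|\le(1-c)|\Delta'|$, and (b) follows by iteration.

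Since $I_{n+1}\subset T^{q_{n+1}}I_n$, Denjoy's inequality also gives
$$
|T^jI_{n+1}|\le C|T^jI_n|\,,\qquad0\le j<q_n\,.
\tag{2.4}
$$

Now let $T$ be critical. Then (2.4) holds because the two atoms are adjacent. Every atom of $\mathcal P_n$ contains at least two atoms of $\mathcal P_{n+2}$. This yields (b), both for the partitions $\mathcal P_n$ and for the partitions $T^{-1}\mathcal P_n$.

To prove (a), we use that the Schwarzian derivative satisfies $|\mathcal ST(y)|\le C\operatorname{dist}(y,\xi)^{-2}$. By the chain rule and bounded distortion,
$$
|I_n|^2\,|\mathcal S(T^j)|\le C\sum_{0\le i<j}\frac{|T^iI_n|^2}{\operatorname{dist}(T^iI_n,\xi)^2}\qquad\text{on }I_n\,.
$$
Let $J_k'=T^{-1}J_k$. The arcs in this sum are atoms of $T^{-1}\mathcal P_n$ that lie outside $J_n'$. Those in $J_k'\setminus J_{k+1}'$ have distance at least $c|J_k'|$ from $\xi$, length at most $C\kappa^{n-k}|J_k'|$, and total length at most $|J_k'|$. So they contribute $O(\kappa^{n-k})$. Those outside $J'_{n_0}$ contribute $O(1)$. Hence $|\mathcal S(T^j)|\le C|I_n|^{-2}$.

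The function $u=(DT^j)^{-1/2}$ is comparable to a constant on $I_n$ and satisfies $D^2u=-\frac12\mathcal S(T^j)u$. By the mean value theorem, $|Du|\le Cu/|I_n|$. This implies (a).

In both cases, (a) shows that $|I_n|\nu_n\asymp\sum_{j<q_{n+1}}|T^jI_n|$. By (2.4), this sum lies between $c$ and $1$. This proves (c). ∎

The next lemma contains everything that we need to know about the weights.

**Lemma 2.2.** *There exist $c_0,c_1\in(0,1)$, depending only on $T$, such that the weights in (2.3) have the following properties.*

*(a) $P_t(x)\ge c_0P_t(y)$ for all $x,y\in I_N$, and $\sum_t\operatorname{Var}P_t\le C$.*

*(b) $P_t\le C\kappa^{N-n}$.*

*(c) If $N=n+3$ or $N=n+4$, then there is a family of disjoint pairs $t<t'$ of consecutive visits to $I_n$ such that $\sum\min\{P_t,P_{t'}\}\ge c_1$ on $I_N$. Each of these pairs satisfies $t'-t\in\{q_{n+1},\,q_n+q_{n+1}\}$.*

**Proof.** If $f$ is a sum of functions $DT^j$ with $j<q_{N+1}$, then $\operatorname{Var}f\le C\inf f$ on $I_N$, by Lemma 2.1(a). Since $P_t$ is a ratio of two such sums, $\operatorname{Var}\log P_t\le C$. Together with $\sum_tP_t=1$, this implies (a).

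By parts (a) and (c) of Lemma 2.1, $P_t$ is comparable to the sum of $|T^jI_N|$ over the pass that starts at $t$. These arcs lie in distinct atoms of $\mathcal P_n$. So (b) follows from Lemma 2.1(b).

Consider (c). Two consecutive visits to $I_n$ are separated by one long pass and at most one short pass. This gives the values of $t'-t$. There are at least two visits. The first two occur at the times $q_n$ and $q_n+q_{n+1}$ if $N=n+3$, and at the times $0$ and $q_n+q_{n+1}$ if $N=n+4$.

If $T$ is critical, this one pair suffices. Indeed, $T^{q_n}I_n$ and $I_n$ are adjacent atoms of $\mathcal P_n$, so $DT^{q_n}(x_0)\asymp1$ for every $n$. By bounded distortion, $DT^{q_n}\asymp1$ on $I_{n+1}$. Hence
$$
DT^{q_n+q_{n+1}}(x_0)=DT^{q_n}(T^{q_{n+1}}x_0)\,DT^{q_{n+1}}(x_0)\asymp1\,.
$$
It follows that $DT^t\asymp1$ on $I_N$ for both times in the pair. For these times, $P_t\asymp|I_N|/|I_n|\asymp1$.

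Let now $T$ be of Denjoy class. Every short pass is adjacent to a long pass, and a time shift by $q_n$ or $-q_n$ moves it into that long pass. By Denjoy's inequality, its weight is at most $C$ times the weight of the long pass. So the visits to $I_n$ carry a total weight of at least $c$. By Denjoy's inequality and Lemma 2.1(c), consecutive visits have comparable weights. It remains to pair the first visit with the second, the third with the fourth, and so on. ∎

## 3. The renormalized pair and the rotation number

Identify $\mathbb R^2$ with $\mathbb C$. A real $2\times2$ matrix acts as $Mu=[M]_+u+[M]_-\bar u$, where $[M]_\pm\in\mathbb C$. We have
$$
[MM']_+=[M]_+[M']_++[M]_-\overline{[M']_-}\,,\qquad
[MM']_-=[M]_+[M']_-+[M]_-\overline{[M']_+}\,,
\tag{3.1}
$$
as well as $\|M\|=|[M]_+|+|[M]_-|$ and $\det M=|[M]_+|^2-|[M]_-|^2$. So for $M\in{\rm SL}(2,\mathbb R)$, the number $|[M]_-|$ measures the distance from $M$ to ${\rm SO}(2)$.

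If $X$ has trace zero, we write $[X]_+=ib(X)$ and $[X]_-=z(X)$. Then $b(X)$ is real, and
$$
b(R_\theta^{-1}XR_\theta)=b(X)\,,\qquad z(R_\theta^{-1}XR_\theta)=e^{-4\pi i\theta}z(X)\,.
\tag{3.2}
$$

In this section the level $n$ is fixed. Denote by $F$ and $G$ the two branches of $\hat A_n$, on $I_n$ and $I_{n+1}$, respectively. Computing $A^{q_n+q_{n+1}}(x_0)$ in two ways gives the commutation relation
$$
F(T^{q_n}x_0)\,G(x_0)=G(T^{q_{n+1}}x_0)\,F(x_0)\,.
\tag{3.3}
$$
Define
$$
\epsilon_n=\sup_{J_n}\bigl|[\hat A_n]_-\bigr|\,,\qquad
\delta_n=\int_{J_n}\|\hat g_n\|\,\hat\nu_n\,dx=\int_{J_n}\|\hat A_n^{-1}D\hat A_n\|\,dx\,.
\tag{3.4}
$$
Throughout this section we assume that $\epsilon_n$ and $\delta_n$ are less than a small absolute constant. Then the variations of $F$ and $G$ are $O(\delta_n)$.

Our first observation is that the mean of $b(\hat g_n)$ is of second order.

**Proposition 3.1.** $\ \bigl|\int_{J_n}b(\hat g_n)\,\hat\nu_n\,dx\bigr|\le C\epsilon_n(\epsilon_n+\delta_n)$.

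**Proof.** From $D\hat A_n=\hat\nu_n\hat A_n\hat g_n$ and (3.1) we get
$$
D\arg[\hat A_n]_+=b(\hat g_n)\hat\nu_n+O\bigl(\epsilon_n\|\hat g_n\|\hat\nu_n\bigr)\,.
$$
Consider the increment of $\arg[F]_+$ from $x_0$ to $T^{q_n}x_0$, and the increment of $\arg[G]_+$ from $x_0$ to $T^{q_{n+1}}x_0$. By (3.1) and (3.3), they agree modulo $2\pi$ up to $O(\epsilon_n^2)$. Both are $O(\delta_n)$, so they agree up to $O(\epsilon_n^2)$ as real numbers. The two paths leave $x_0$ in opposite directions. Thus, the difference of the two increments is $\pm\int_{J_n}D\arg[\hat A_n]_+\,dx$. ∎

Next we determine the angles of $F$ and $G$. Fix a continuous lift of the action of $A$ on rays, and let $\rho\in\mathbb R$ be the corresponding value of $\operatorname{rot}(A)$. Let $\varphi_n$ be the translation number of the resulting lift of the single matrix $A^{q_n}(x_0)$, and set
$$
d_n=\varphi_n-q_n\rho\,.
$$
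These numbers do not change when $A$ is conjugated by a constant matrix in ${\rm SL}(2,\mathbb R)$.

**Proposition 3.2.** *We have $F=R_{\varphi_{n+1}}+O(\epsilon_n+\delta_n)$ and $G=R_{\varphi_n}+O(\epsilon_n+\delta_n)$. Furthermore,*
$$
|d_{n+1}|\le\frac{\alpha_{n+1}}{\alpha_n}|d_n|+C(\epsilon_n+\delta_n)\,.
\tag{3.5}
$$

**Proof.** The displacement of a ray under the lift of $F(x)$ varies by $O(\epsilon_n+\delta_n)$, as the ray and the point $x\in I_n$ vary. A translation number lies between the smallest and the largest displacement. So all these displacements equal $\varphi_{n+1}+O(\epsilon_n+\delta_n)$. The same holds for $G$, with $\varphi_n$. This proves the first claim.

An orbit of $T$ visits $I_n$ and $I_{n+1}$ with frequencies $\alpha_n$ and $\alpha_{n+1}$. Adding up the displacements over successive returns to $J_n$, we obtain
$$
\rho=\alpha_n\varphi_{n+1}+\alpha_{n+1}\varphi_n+O\bigl(\alpha_n(\epsilon_n+\delta_n)\bigr)\,.
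$$
Now (3.5) follows from the last identity in (2.1). ∎

To pass to the next level, we have to multiply an arbitrarily large number of values of $F$. By a *partial product of level $n$* we mean a matrix $A^t(x)$, where $x\in J_{n+1}$, and where $t\ge0$ is the time of a visit to $J_n$ that occurs no later than the first return to $J_{n+1}$. Explicitly, such a product is the identity, or $F(x)$ with $x\in I_{n+2}$, or
$$
F(y_k)\cdots F(y_1)G(x)\,,\qquad y_i=T^{q_n+(i-1)q_{n+1}}x\,,
\tag{3.6}
$$
with $x\in I_{n+1}$ and $0\le k\le a_{n+2}$. The points $y_1,\ldots,y_k$ form a monotone sequence in $I_n$.

Denote by $\|s\|_{\mathbb T}$ the distance from $s\in\mathbb R$ to the nearest integer.

**Lemma 3.3.** *Assume that $\|2\varphi_{n+1}\|_{\mathbb T}\ge\gamma>0$ and $\epsilon_n+\delta_n\le c\gamma$, with $c$ sufficiently small. Then there exists a constant matrix $B\in{\rm SL}(2,\mathbb R)$, with $\|B-\mathbf 1\|\le C\epsilon_n/\gamma$, such that every partial product $M$ of level $n$ for the cocycle $B^{-1}AB$ satisfies $|[M]_-|\le C\delta_n/\gamma$. The quantities (3.4) for this cocycle at level $n+1$ satisfy*
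$$
\epsilon_{n+1}\le C\delta_n/\gamma\,,\qquad
\delta_{n+1}\le\bigl(1+C(\epsilon_n+\delta_n)/\gamma\bigr)\delta_n\,.
\tag{3.7}
$$
*Here $\epsilon_n$ and $\delta_n$ refer to the original cocycle.*

**Proof.** If $X$ has trace zero and $|z(X)|<|b(X)|$, then there is a unique positive symmetric matrix $U\in{\rm SL}(2,\mathbb R)$ such that $z(U^{-1}XU)=0$. This matrix is a smooth function of $z(X)/b(X)$, and it is the identity when $z(X)=0$.

We apply this to the traceless part of $F(y)$, for which $b=\operatorname{Im}[F(y)]_+$ and $z=[F(y)]_-$. By Proposition 3.2 we have $|b|\ge\gamma$, and thus $|z/b|\le\frac12$. This yields
$$
F(y)=U(y)R(y)U(y)^{-1}\,,\qquad
\|U(x_0)-\mathbf 1\|\le C\epsilon_n/\gamma\,,\qquad
\operatorname{Var}U\le C\delta_n/\gamma\,,
$$
with $R(y)\in{\rm SO}(2)$. Choose $B=U(x_0)$ and conjugate $A$ by $B$. Then $U$ gets replaced by $B^{-1}U$, so that now $U(x_0)=\mathbf 1$ and $F(x_0)=R_{\varphi_{n+1}}$.

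By (3.3) we have $F(x_0)G(x_0)-G(x_0)F(x_0)=O(\delta_n)$. The minus part of this commutator is $2i\sin(2\pi\varphi_{n+1})[G(x_0)]_-$. Hence $|[G]_-|\le C\delta_n/\gamma$ at $x_0$, and therefore on all of $I_{n+1}$.

The product $F(y_k)\cdots F(y_1)$ consists of rotations, the two outer factors $U(y_k)$ and $U(y_1)^{-1}$, and the factors $U(y_{i+1})^{-1}U(y_i)$. Since the sequence $y_i$ is monotone,
$$
\sum_i\bigl\|U(y_{i+1})^{-1}U(y_i)-\mathbf 1\bigr\|\le C\operatorname{Var}U\le C\delta_n/\gamma\,.
$$
This proves the bound on partial products, independently of $k$. The values of $\hat A_{n+1}$ are partial products, so we obtain the first inequality in (3.7).

For the second inequality, multiply (2.3) for $N=n+1$ by $\nu_{n+1}$, take norms, and integrate over $I_{n+1}$. Then add the integral of $\|g_n\|\nu_n$ over $I_{n+2}$. The arcs $T^tI_{n+1}$ with $t\in\mathcal T(n,n+1)$, together with $I_{n+2}$, partition $J_n$. So the result is at most $\delta_n$, up to the factors $\|B\|^2$ and $\sup\|A^t\|^2$. ∎

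## 4. Convergence to rotations

Lemma 3.3 shows that $\delta_n$ cannot grow much in one step. We now prove that it decays over many steps. Call a level $l$ *nonresonant* if
$$
\|2q_{l+1}\rho\|_{\mathbb T}\ge\tfrac18\qquad\text{and}\qquad\|2(q_l+q_{l+1})\rho\|_{\mathbb T}\ge\tfrac18\,.
\tag{4.1}
$$
We say that $\hat g_n$ has *size $\sigma$* if, on $J_n$,
$$
\operatorname{osc}b(\hat g_n)\le\sigma\,,\qquad|z(\hat g_n)|\le\sigma\,,\qquad\|\hat g_n\|\le3\sigma\,.
\tag{4.2}
$$
Here $\operatorname{osc}$ is the difference between the supremum and the infimum. Notice that (4.2) implies $\delta_n\le3\sigma$.

**Lemma 4.1.** *There exist $C_1\ge1$ and $0<w\le\frac1{14}$, depending only on $T$, with the following property. Let $m\ge8$, $N=n+m$, and $l=N-4$. Let $0<\sigma\le\eta\le\frac1{10}$. Assume that*

*(i) $\hat g_n$ has size $\sigma$, and $\operatorname{Var}\hat g_n\le V$;*

*(ii) $|[A^t]_-|\le\eta$ on $I_k$, for $n\le k\le N$ and $t\in\mathcal T(n,k)$;*

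*(iii) $\hat A_l$ is within $\eta$ of $R_{q_{l+1}\rho}$ on $I_l$, and within $\eta$ of $R_{q_l\rho}$ on $I_{l+1}$.*

*Set $\zeta=\kappa^mV+\eta\sigma$. Then*
$$
\begin{aligned}
\operatorname{Var}\hat g_N&\le C_1(\sigma+\kappa^mV)\,,\\
\operatorname{osc}b(\hat g_N)&\le(1-2w)\sigma+C_1\zeta\,,\\
|z(\hat g_N)|&\le(1+C_1\eta)\sigma\,.
\end{aligned}
\tag{4.3}
$$
*If $l$ is nonresonant, then in addition $|z(\hat g_N)|\le(1-2w)\sigma+C_1\zeta$.*

**Proof.** Let $b_-$ and $b_+$ be the infimum and supremum of $b(\hat g_n)$. For $n\le k\le N$, write (2.3) as
$$
g_k=\sum_{t\in\mathcal T(n,k)}P_tX_t\,,\qquad X_t=(A^t)^{-1}(\hat g_n\circ T^t)A^t\,.
$$
By (ii) and (3.2), each $X_t$ satisfies
$$
b_--C\eta\sigma\le b(X_t)\le b_++C\eta\sigma\,,\qquad|z(X_t)|\le(1+C\eta)\sigma\,.
\tag{4.4}
$$
By convexity, $g_k$ satisfies the same bounds. Since $\hat g_N$ consists of $g_N$ and a restriction of $g_{N-1}$, this proves the third inequality in (4.3).

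The arcs $T^tI_k$ with $t\in\mathcal T(n,k)$ have disjoint interiors, and each lies in $I_n$ or in $I_{n+1}$. By the product rule and (ii), the variation of $A^t$ on $I_k$ is at most $C\delta_n\le C\sigma$. Hence
$$
\operatorname{Var}X_t\le C\operatorname{Var}_{T^tI_k}\hat g_n+C\sigma^2\,.
$$
Using parts (a) and (b) of Lemma 2.2, we obtain
$$
\sum_t(\sup P_t)\operatorname{Var}X_t\le C\kappa^{k-n}V+C\sigma^2\,,\qquad
\sum_t(\operatorname{Var}P_t)\sup\|X_t\|\le C\sigma\,.
\tag{4.5}
$$
Taking $k=N$ and $k=N-1$ gives the first inequality in (4.3).

The contraction is obtained in two stages. First we show that the values of $g_l$ have a common part. Fix an interior point $y_0$ of $I_l$. For $y\in I_l$ we have
$$
g_l(y)=c_0g_l(y_0)+\sum_t\bigl[P_t(y)-c_0P_t(y_0)\bigr]X_t(y)
+c_0\sum_tP_t(y_0)\bigl[X_t(y)-X_t(y_0)\bigr]\,.
$$
The coefficients in the first sum are nonnegative and add up to $1-c_0$. The second sum is $O(\zeta)$ by (4.5). Let $b_*=b(g_l(y_0))$ and $z_*=z(g_l(y_0))$. Then, on $I_l$,
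$$
\begin{gathered}
(1-c_0)b_--C\zeta\le b(g_l)-c_0b_*\le(1-c_0)b_++C\zeta\,,\\
|z(g_l)-c_0z_*|\le(1-c_0)\sigma+C\zeta\,.
\end{gathered}
\tag{4.6}
$$

In the second stage, let $k=N$ or $k=N-1$, and use (2.3) to express $g_k$ in terms of $\hat g_l$. All terms in this representation satisfy bounds of the form (4.4). By Lemma 2.2(c), the visits to $I_l$ carry a weight of at least $c_1$, and (4.6) applies to them. Since $b_*$ lies within $C\eta\sigma$ of $[b_-,b_+]$, we get
$$
b_-+c_0c_1(b_*-b_-)-C\zeta\le b(g_k)\le b_+-c_0c_1(b_+-b_*)+C\zeta\,.
$$
These bounds are the same for both values of $k$. Thus $\operatorname{osc}b(\hat g_N)\le(1-c_0c_1)\sigma+C\zeta$.

Assume now that $l$ is nonresonant. Let $x\in I_k$, and let $t<t'$ be one of the pairs from Lemma 2.2(c). The matrix $A^{t'-t}(T^tx)$ is a product of one or two values of $\hat A_l$. By (iii), it equals $R_{(t'-t)\rho}+O(\eta)$. So by (3.2), the $z$-components of the two terms, without their weights, add up to a number of modulus
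$$
\Bigl|z\bigl(g_l(T^tx)\bigr)+e^{-4\pi i(t'-t)\rho}z\bigl(g_l(T^{t'}x)\bigr)\Bigr|+O(\eta\sigma)\,.
$$
By (4.1) we have $|1+e^{-4\pi i(t'-t)\rho}|\le2\cos\frac\pi8<2-\frac17$. In view of (4.6), the above modulus is at most $(2-c_0/7)\sigma+C\zeta$.

We use this bound with weight $\min\{P_t,P_{t'}\}$ for each pair, and (4.4) for the remaining weight. The result is $|z(g_k)|\le(1-c_0c_1/7)\sigma+C\zeta$. So the lemma holds with $w=c_0c_1/14$. ∎

**Convention 2.** From now on $K=4C_1$, and $m\ge8$ is a fixed integer such that $4C_1K\kappa^m\le w$. We group the levels into blocks $[N_i,N_{i+1})$, where $N_i=n_0+im$ for $i\ge0$. Block $i$ is called *good* if the level $N_{i+1}-4$ is nonresonant.

Given $\tau>0$, let $\mathcal D_\tau$ be the set of all $\rho\in\mathbb T$ with the following two properties.

- $\|2q_n\rho\|_{\mathbb T}\ge\tau n^{-2}$ for all $n\ge1$.

- For every $i$, at least $i/3-1/\tau$ of the first $i$ blocks are good.

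These sets are closed, and they increase as $\tau$ decreases. By the Borel–Cantelli lemma, almost every $\rho$ has the first property for some $\tau$. By Weyl's metric theorem, if $(s_i)$ is a strictly increasing sequence of integers, then $(s_i\rho)$ is equidistributed modulo $1$ for almost every $\rho$. So for almost every $\rho$, each condition in (4.1) holds for a set of blocks of density $\frac34$, and the good blocks have lower density at least $\frac12$. It follows that
$$
|\mathcal D_\tau|\to1\qquad\text{as }\tau\to0\,.
\tag{4.7}
$$

**Theorem 4.2.** *There exists $\beta>0$, depending only on $T$, with the following property. Given $\tau,s>0$, there exists $r>0$ such that, if $\|A-R_\theta\|_{\mathcal F}<r$ for some $\theta$ and $\rho=\operatorname{rot}(A)\in\mathcal D_\tau$, then there is a constant matrix $B_\infty\in{\rm SL}(2,\mathbb R)$, with $\|B_\infty-\mathbf 1\|\le s$, for which the cocycle $B_\infty^{-1}AB_\infty$ satisfies*
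$$
\sup_{I_n}\|A_n-R_{q_{n+1}\rho}\|\le se^{-\beta n}\,,\qquad|[M]_-|\le se^{-\beta n}\,,
\tag{4.8}
$$
*for all $n\ge n_0$ and all partial products $M$ of level $n$.*

**Proof.** Let $\sigma_*>0$ be small. Define a sequence $n\mapsto\sigma_n$ that is constant on each block, by setting $\sigma_{N_0}=\sigma_*$ and
$$
\sigma_{N_{i+1}}=\bigl(1+(i+2)^{-2}\bigr)\sigma_{N_i}\times
\begin{cases}1-w&\text{if block $i$ is good,}\\ 1&\text{otherwise.}\end{cases}
$$
Since $\rho\in\mathcal D_\tau$, we have
$$
\sigma_n\le C_\tau\sigma_*e^{-2\beta n}\,,
\tag{4.9}
$$
with $\beta>0$ depending only on $T$, and $C_\tau$ only on $T$ and $\tau$. Consequently, a fixed power of $n$ times a fixed positive power of $\sigma_n$ can be made small, uniformly in $n$, by decreasing $\sigma_*$. We will use this finitely many times without further mention.

We construct matrices $B_n\in{\rm SL}(2,\mathbb R)$ by induction, starting with $B_{n_0}=\mathbf 1$. A statement is said to hold in frame $n$ if it holds for the cocycle $B_n^{-1}AB_n$. The induction hypotheses are that, in frame $n$,
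$$
\epsilon_n\le\sigma_n^{4/5}\,,\qquad\delta_n\le4\sigma_n\,,
\tag{4.10}
$$
and that, if $n$ is the first level of a block, then
$$
\hat g_n\text{ has size }\sigma_n\,,\qquad\operatorname{Var}\hat g_n\le K\sigma_n\,.
\tag{4.11}
$$
Only a fixed number of factors $A$ enter at level $n_0$. So $\epsilon_{n_0}$, $\sup\|\hat g_{n_0}\|$, $\operatorname{Var}\hat g_{n_0}$, and $d_{n_0}$ are all $O(r)$. We choose $r$, after $\sigma_*$, in such a way that (4.10) and (4.11) hold for $n=n_0$, and $|d_{n_0}|\le\sigma_*$.

Assume that the hypotheses hold up to level $n$. Iterating (3.5) gives
$$
|d_{n+1}|\le\frac{\alpha_{n+1}}{\alpha_{n_0}}\sigma_*+C\sum_{k=n_0}^n\frac{\alpha_{n+1}}{\alpha_{k+1}}\sigma_k^{4/5}\le C\sigma_n^{4/5}\,.
\tag{4.12}
$$
Here we have used that $\alpha_{k+2}\le\alpha_k/2$, and that $\sigma_k\le2^{1+(n-k)/8}\sigma_n$. It follows that
$$
\|2\varphi_{n+1}\|_{\mathbb T}\ge\tau(n+1)^{-2}-2|d_{n+1}|\ge\sigma_n^{1/10}\,.
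$$
So Lemma 3.3 applies in frame $n$, with $\gamma=\sigma_n^{1/10}$. It yields a matrix $B$, and we set $B_{n+1}=B_nB$. Then
$$
\|B_n^{-1}B_{n+1}-\mathbf 1\|\le C\sigma_n^{7/10}\,,\qquad|[M]_-|\le C\sigma_n^{9/10}\,,
\tag{4.13}
$$
for all partial products $M$ of level $n$ in frame $n+1$. In particular, $\epsilon_{n+1}\le\sigma_{n+1}^{4/5}$.

Let $N_i$ be the first level of the block that contains $n$. Then $\delta_{N_i}\le3\sigma_n$ by (4.11). Applying (3.7) at most $m$ times, and using that $\sigma_{n+1}\ge\frac{13}{14}\sigma_n$, we get
$$
\delta_{n+1}\le3\bigl(1+C\sigma_n^{7/10}\bigr)^m\sigma_n\le4\sigma_{n+1}\,.
$$
This proves (4.10) at level $n+1$.

It remains to recover (4.11) when a block has been completed. Changing notation, let $n=N_i$ and $N=N_{i+1}$. Set $\eta=\sigma_n^{1/2}$. We verify the hypotheses of Lemma 4.1 in frame $N$. By (4.13), the frames $n,\ldots,N$ differ from each other by $O(m\sigma_n^{7/10})$, which is much less than $\eta$.

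- Hypothesis (i) holds with $\sigma=(1+\eta)\sigma_n$ and $V=2K\sigma_n$, by (4.11).

- For (ii), cut the orbit segment that defines $A^t(x)$ at its last visits to $J_{k-1},J_{k-2},\ldots,J_n$. This writes $A^t(x)$ as a product of at most $m$ partial products of levels between $n$ and $N-1$. So (ii) follows from (4.13).

- Hypothesis (iii) follows from Proposition 3.2 in frame $l$, together with (4.12).

By our choice of $m$, we have $C_1\kappa^mV\le\frac w2\sigma_n$. Thus Lemma 4.1 gives
$$
\operatorname{Var}\hat g_N\le2C_1\sigma_n\le K\sigma_N\,,\qquad
\operatorname{osc}b(\hat g_N)\le(1-w)\sigma_n\le\sigma_N\,.
$$
If block $i$ is good, it also gives $|z(\hat g_N)|\le(1-w)\sigma_n\le\sigma_N$. Otherwise,
$$
|z(\hat g_N)|\le(1+C\eta)\sigma_n\le\bigl(1+(i+2)^{-2}\bigr)\sigma_n=\sigma_N\,.
$$
By Proposition 3.1 and (4.10), the mean of $b(\hat g_N)$ with respect to the probability density $\hat\nu_N$ is $O(\sigma_N^{8/5})$. Hence $|b(\hat g_N)|\le2\sigma_N$ and $\|\hat g_N\|\le3\sigma_N$. This proves (4.11) at level $N$ and completes the induction.

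By (4.9) and (4.13), the matrices $B_n$ converge to a limit $B_\infty$, and
$$
\|B_n^{-1}B_\infty-\mathbf 1\|\le C\sum_{k\ge n}\sigma_k^{7/10}\,.
$$
If $\sigma_*$ is sufficiently small, then $\|B_\infty-\mathbf 1\|\le s$, and (4.8) follows from Proposition 3.2, (4.12), and (4.13). ∎

## 5. Conjugacies and spectral consequences

The conjugacies are constructed from an orbit closure, as in the classical argument of Gottschalk and Hedlund.

**Proof of Theorem 1.4.** By (4.7), we can choose $\tau$ such that $\mathcal D=\mathcal D_\tau$ has measure larger than $1-\varepsilon$. Apply Theorem 4.2 with a small value of $s$ and with $r\le s$. Replace $A$ by $B_\infty^{-1}AB_\infty$.

Given $t\ge0$, choose $N>n_0$ such that $t\le q_N$. Let $x$ be a point in $J_N$ that is not on the two-sided orbit of $x_0$. Cut the segment $x,Tx,\ldots,T^tx$ at its last visits to $J_{N-1},\ldots,J_{n_0}$. This writes $A^t(x)$ as a product of one partial product for each of these levels, and fewer than $q_{n_0+1}$ values of $A$. By (4.8), and by letting $x\to x_0$, we obtain
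$$
\|A^t(x_0)\|\le1+Cs\,,\qquad t\ge0\,.
\tag{5.1}
$$

If $T^tx_0$ lies in the interior of $J_n$, and if $x$ is sufficiently close to $x_0$, then only partial products of level $n$ or higher are needed. In this case
$$
\bigl|[A^t(x_0)]_-\bigr|\le Ce^{-\beta n}\,.
\tag{5.2}
$$
A partial product of level $k$ has at most $a_{k+2}+1$ factors, and each is a value of $A_k$ or $A_{k-1}$. So if (1.4) holds and $n$ is large, then the first bound in (4.8) improves (5.2) to
$$
\|A^t(x_0)-R_{t\rho}\|\le C\sum_{k\ge n}a_{k+2}e^{-\beta k}\,,
\tag{5.3}
$$
and the right hand side tends to zero as $n\to\infty$.

Let $\Gamma$ be the closure in $\mathbb T\times{\rm SL}(2,\mathbb R)$ of the forward orbit of $(x_0,\mathbf 1)$ under the map
$$
(x,W)\mapsto\bigl(Tx,\,A(x)WR_{-\rho}\bigr)\,.
$$
The set $\Gamma$ is forward invariant. It is compact by (5.1), and it projects onto $\mathbb T$ since $T$ is minimal. By (5.2), its fiber over $x_0$ is contained in ${\rm SO}(2)$. If (1.4) holds, then this fiber is $\{\mathbf 1\}$, by (5.3).

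Let $(x,W)$ and $(x,W')$ be two points in $\Gamma$. Under iteration, the matrix $W^{-1}W'$ gets conjugated by rotations. Iterating along a sequence of times for which $T^tx\to x_0$, we see that $W^{-1}W'\in{\rm SO}(2)$. If (1.4) holds, we see that $W=W'$.

Thus $B(x)=(WW^\top)^{1/2}$ is independent of the choice of $(x,W)\in\Gamma$. The function $B$ has a compact graph, so it is continuous. Since $B(x)\in W\,{\rm SO}(2)$, the invariance of $\Gamma$ implies that $B(Tx)^{-1}A(x)B(x)\in{\rm SO}(2)$. By (5.1) we have $\|B-\mathbf 1\|\le Cs$.

If (1.4) holds, then $\Gamma$ itself is the graph of a continuous function $W$, and $A(x)W(x)=W(Tx)R_\rho$. Multiplying $B$ and $W$ from the left by $B_\infty$ yields the desired conjugacies for the original cocycle, provided that $s$ is sufficiently small. ∎

For the last proof we need three standard facts about the operators (1.1) with $v$ continuous. Let $k(E)$ be the integrated density of states, and let $L(E)$ be the Lyapunov exponent of $S_E$.

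- The function $k$ is continuous, and $k(E)=1-2\rho(E)$, where $\rho(E)\in[0,\frac12]$ is the fibered rotation number of $S_E$ [6,8].

- The Thouless formula $L(E)=\int\log|E-E'|\,dk(E')$ holds for all $E\in\mathbb C$ [7].

- On a Borel set of energies for which all solutions of $H_xu=Eu$ are bounded, the spectral measure of $H_x$ is equivalent to Lebesgue measure [10,15].

**Proof of Theorem 1.2.** It suffices to construct a set $\mathcal E$ of measure at least $4-C\varepsilon$, for small $\varepsilon>0$.

Consider the energies $E=2\cos(2\pi\theta)$ with $\varepsilon\le\theta\le\frac12-\varepsilon$. Choose $Q_E\in{\rm SL}(2,\mathbb R)$, depending continuously on $E$, such that $Q_E^{-1}S_EQ_E=R_\theta$ when $v=0$. For general $v$, set $A=Q_E^{-1}S_EQ_E$. Then $\|A-R_\theta\|_{\mathcal F}$ and $|\rho(E)-\theta|$ tend to zero with $\|v\|_{\mathcal F}$, uniformly in these energies.

Let $\mathcal E$ be the compact set of such energies for which $\rho(E)$ belongs to the set $\mathcal D$ from Theorem 1.4. If $\|v\|_{\mathcal F}$ is sufficiently small, then that theorem applies to every $E\in\mathcal E$. This proves (b), and hence (a). Part (c) follows by applying $Q_EW(T^tx)R_{t\rho}$ to the two eigenvectors of a rotation.

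What remains is to estimate the Lebesgue measure of $\mathcal E$. The set $\rho(\mathcal E)$ contains $\mathcal D\cap[2\varepsilon,\frac12-2\varepsilon]$, so
$$
\int_{\mathcal E}dk\ge1-10\varepsilon\,.
\tag{5.4}
$$

Fix $E\in\mathcal E$. For $y>0$ we have
$$
Q_E^{-1}S_{E+iy}Q_E=A(\mathbf 1+iyY)\,,\qquad
Y=Q_E^{-1}\begin{bmatrix}0&0\\-1&0\end{bmatrix}Q_E\,.
$$
The matrix $Y$ is real and nilpotent, so $\|Y\|=2|b(Y)|$. Taking traces in the case $v=0$ gives $1=\operatorname{tr}(R_\theta Y)=-2b(Y)\sin(2\pi\theta)$. Thus $|b(Y)|=(4-E^2)^{-1/2}$.

The product of $t$ factors $A(\mathbf 1+iyY)$ along an orbit equals
$$
A^t(\mathbf 1+iyY_{t-1})\cdots(\mathbf 1+iyY_0)\,,\qquad Y_j=(A^j)^{-1}YA^j\,.
$$
By (1.5) we have $\|A^j\|\le1+C\varepsilon$. Since $Y_j$ is nilpotent, this implies $|b(Y_j)|\le(1+C\varepsilon)|b(Y)|$. Furthermore, for the operator norm on $\mathbb C^2$,
$$
\|\mathbf 1+iyY_j\|^2=\bigl\|\mathbf 1+iy(Y_j-Y_j^\top)+y^2Y_j^\top Y_j\bigr\|\le1+2y|b(Y_j)|+y^2\|Y_j\|^2\,.
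$$
Given that $L(E)=0$, the Thouless formula now yields
$$
\frac12\int\log\Bigl(1+\frac{y^2}{(E-E')^2}\Bigr)dk(E')=L(E+iy)\le\frac{(1+C\varepsilon)\,y}{\sqrt{4-E^2}}+C_\varepsilon y^2\,,
\tag{5.5}
$$
with $C_\varepsilon$ independent of $E\in\mathcal E$.

In particular, $k(E+y)-k(E-y)$ is bounded by a constant times $y$, for all $E\in\mathcal E$ and $y\le1$. So the restriction of $dk$ to $\mathcal E$ is absolutely continuous. If $k$ is differentiable at $E$, then the left hand side of (5.5), divided by $y$, tends to $\pi k'(E)$ as $y\to0$. Hence
$$
k'(E)\le(1+C\varepsilon)\,k_0'(E)\,,\qquad k_0'(E)=\frac1{\pi\sqrt{4-E^2}}\,,
$$
for almost every $E\in\mathcal E$. Combined with (5.4), this gives $\int_{\mathcal E}k_0'\,dE\ge1-C\varepsilon$. The function $k_0'$ is a probability density on $[-2,2]$ and is bounded from below by $\frac1{2\pi}$. So the complement of $\mathcal E$ in $[-2,2]$ has Lebesgue measure at most $C\varepsilon$. ∎
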